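\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\nsg}{\trianglelefteq}

\begin{document}

\title{{\bf Gromov's theorem at a singly exponential scale,\\ and eigenvalue multiplicity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group, and suppose that one ball in a Cayley graph of $G$ satisfies
$|B(R)|\leq R^L$, where $R\geq \exp(CL\log^4(2L))$. We show that $G$ has a normal subgroup of index
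$(2L)^{O(L)}$ which is nilpotent of class $O(L)$ modulo a subgroup contained in $B(\sqrt R)$.
The best effective scale known before, due to Shalom and Tao, was doubly exponential in $L$.
In particular, growth at most $\exp(\varepsilon(\log n)^2/(\log\log n)^4)$ forces virtual nilpotence.

If $G$ is finite, with doubling constant $c$ and diameter $D\geq\exp(C\log c\,(\log\log 2c)^4)$, we deduce that
a normal subgroup of index $c^{O(\log\log 2c)}$ maps onto a cyclic group of order at least $D/c^{O(\log\log 2c)}$,
and that the second eigenvalue of the Laplacian has multiplicity $c^{O(1)}$.
Lee and Makarychev obtained index $\exp\exp(O(\log^2c))$ and multiplicity $\exp(O(\log^2 c))$.
The polynomial bound fails without a lower bound on the diameter.
\end{abstract}

\section{Introduction}

Fix a group $G$ and a finite symmetric generating set $S$. Write $|g|$ for the word length of $g\in G$, and
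$B(R)=\{g: |g|\leq R\}$. Gromov \cite{Gromov} proved that if $|B(R)|$ is bounded by a polynomial in $R$, then $G$ is
virtually nilpotent. This says nothing about a finite group. To obtain a statement that does, one has to determine
how large $R$ must be before slow growth has algebraic consequences, and to bound the index.

Lee and Makarychev obtained such a statement by adapting Kleiner's proof \cite{Kleiner} of Gromov's theorem.
Their hypothesis is a bound on the {\em doubling constant} $c=\max_{R>0}|B(2R)|/|B(R)|$.
All logarithms below are to base $2$.

\begin{theorem}[Lee and Makarychev \cite{LM}]\label{thm:LM}
If $G$ is finite, then the following holds with $k=\exp(O(\log^2c))$.
\begin{enumerate}
\item $G$ has a representation of dimension at most $k$ with image of order at least $c^{-O(1)}|G|^{1/\log c}$.
\item A normal subgroup of index $O(k)^{k^2}$ maps onto $\Z_M$, where $M\geq c^{-O(1)}|G|^{1/(k\log c)}$.
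\end{enumerate}
\end{theorem}

They asked whether polynomial growth could replace doubling. Later work falls into two kinds.
Shalom and Tao \cite{ST} proved that a single inequality $|B(R)|\leq R^L$ implies virtual nilpotence once
$R\geq\exp\exp(CL^C)$. Their bound on the class is $C^L$, and they get a usable bound on the index only for a polycyclic subgroup.
The theorem of Breuillard, Green and Tao on approximate groups \cite{BGT} leads to much sharper conclusions,
including the optimal index (Tessera and Tointon \cite{TT}) and, for finite groups, a cyclic quotient as large as the diameter
(Breuillard and Tointon \cite{BT}). These results, however, hold only beyond an ineffective scale.

We obtain conclusions of the second kind at a scale which is singly exponential, with a nearly linear exponent. Put
$$
E(L)=2^{CL\log^4(2L)},
$$
where $C$ is a sufficiently large absolute constant. All constants in this paper are effective, and the
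classification of finite simple groups is not used.

\begin{theorem}\label{thm:main}
Let $L\geq1$, and suppose that $|B(R)|\leq R^L$ for some $R\geq E(L)$. Then $G$ has normal subgroups $F\leq N$ such that
\begin{enumerate}
\item $F\subseteq B(R^{1/2})$,
\item $[G:N]\leq\lfloor 22L\rfloor!$, and
\item $N/F$ is nilpotent of class at most $11L$.
\end{enumerate}
\end{theorem}

For a finite group it suffices to compare the order with the diameter.

\begin{theorem}\label{thm:finite}
Let $G$ be finite, of diameter $D$. Suppose that $|G|\leq D^L$, where $L\geq1$ and $D\geq E(L)$.
Then $G$ has normal subgroups $F\leq N$ such that $F\subseteq B(D^{2/3})$, $N/F$ is abelian, $[G:N]\leq (2L)^{O(L)}$, and $N$ maps onto
$\Z_M$ with
$$
M\geq D/(2L)^{O(L)}.
$$
Moreover, $G$ has a representation of dimension $(2L)^{O(L)}$ with image of order at least $M$.
\end{theorem}

Doubling gives $|G|\leq c^{\log D+2}$, so we may take $L=3\log c$. Thus the index in Theorem \ref{thm:LM}(2) drops
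to $c^{O(\log\log 2c)}$, and the factor $k$ disappears from the exponent of $|G|$.
The index $(2L)^{O(L)}$ is optimal up to the implied constant (see Section \ref{sec:cyclic}).
The method also gives new results that make no reference to $L$.

\begin{cor}\label{cor:gap}
There are absolute constants $\varepsilon, n_0>0$ for which the following holds.
\begin{enumerate}
\item If $|B(n)|\leq\exp\left(\varepsilon(\log n)^2/(\log\log n)^4\right)$ for some $n\geq n_0$, then $G$ is virtually nilpotent.
\item Every Cayley graph of a non-abelian finite simple group $G$ has diameter at most
$\exp\big(O(\sqrt{\log|G|}\,(\log\log|G|)^2)\big)$.
\end{enumerate}
\end{cor}

To our knowledge, the best earlier form of (1) for arbitrary groups was that of \cite{ST}, with the bound
$n^{\varepsilon(\log\log n)^\varepsilon}$. Grigorchuk's gap conjecture \cite{Grig} predicts $\exp(n^\beta)$, and we do not reach it.
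It is known for several classes of groups; see \cite{EMST}.
As for (2), far better bounds are known for alternating groups and in bounded rank.
For classical groups of dimension $n$ over $\F_q$, the best general bound has been $q^{O(n\log^2n)}$ \cite{HMPQ}, as recorded in \cite{EMST}.
Part (2) matches this for bounded $q$ and improves on it as $q$ grows. In particular, replacing $E(L)$ by $\exp(O(L^{1-\varepsilon}))$
in Theorem \ref{thm:main} would improve the best known diameter bound for $SL_n(\F_2)$.

\subsection{Proof outline and eigenvalue multiplicity}

As in \cite{ST}, we build an approximate finite-dimensional representation from almost harmonic data, find an element close to the identity,
and take commutators to reach a subgroup of smaller growth. Kleiner's method produces a representation whose dimension is exponential in $L$.
We start instead from an idea of Ozawa \cite{Ozawa} and Erschler and Ozawa \cite{EO}: average the covariance operator
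of a harmonic cocycle along the random walk, and take a spectral projection.

We stop the walk at a geometric time. The averaged operator then satisfies a resolvent equation, and a maximum principle shows that its top
eigenvalues, say $r$ of them, carry a corresponding share of the energy. Consequently the cocycle spreads out in $\Omega(r)$ dimensions,
and the growth that we gain by passing to a subgroup is proportional to $r$. The pigeonhole principle for $r\times r$ matrices
would find an element near the identity at distance $\exp(O(r^2))$. By applying the theorem inductively, we find one at distance $\exp(r^{1+o(1)})$.
Thus the cost of a step is also nearly proportional to $r$, which explains the exponent in $E(L)$.
This argument, in Section \ref{sec:elem}, produces an abelian normal subgroup. Section \ref{sec:nil} turns that into nilpotence.

\medskip
\noindent
{\bf Eigenvalue multiplicity.}
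For finite $G$, let $0=\lambda_1<\lambda_2\leq\cdots$ be the eigenvalues of the Laplacian of the Cayley graph, and let $m_k$ be the
multiplicity of $\lambda_k$. Theorem \ref{thm:LM} was deduced from the estimate $m_k\leq\exp(O(\log c)(\log c+\log k))$.
For abelian $G$, d'Orsi, Jones, Ruotolo, Vadhan and Zhang \cite{dOrsi} proved $m_2\leq 2^{O(|S|)}$, and used codes to show that this is tight.
We argue in the opposite direction to \cite{LM}, from structure to spectrum.

\begin{theorem}\label{thm:mult}
In the setting of Theorem \ref{thm:finite}, assume that $|S|\leq D^{1/100}$. Then $m_k\leq 13^{2L}(k-1)$ for $2\leq k\leq D^{1/100}$,
and $m_k\leq k^{O(L)}$ for all $k\geq2$. In particular, if $G$ is finite with doubling constant $c$ and $D\geq E(3\log c)$, then
$$
m_2\leq c^{O(1)}\qquad\textrm{and}\qquad m_k\leq\exp(O(\log c\log k)).
$$
\end{theorem}

The representation used in \cite{LM} is the second eigenspace, so in this range Theorem \ref{thm:LM}(1) holds with dimension $c^{O(1)}$.
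Some condition on $D$ is necessary.

\begin{theorem}\label{thm:lower}
There are Cayley graphs of finite abelian groups with $c\to\infty$ and $m_2\geq c^{\Omega(\log\log c)}$.
\end{theorem}

For $D\leq c^{o(1)}$, the trivial estimate $m_2\leq|G|$ is already $\exp(o(\log^2c))$. In the remaining window
$c^{\Omega(1)}\leq D<E(3\log c)$ we do not improve the multiplicity bound of \cite{LM}, and we do not treat its Riemannian analog.

\section{Preliminaries}

\subsection{Notation}

Implied constants are absolute. We write $y^x=x^{-1}yx$ and $[x,y]=x^{-1}y^{-1}xy$, and $Z_i(N)$ for the $i$th term of the upper central series of $N$.
A quotient of $G$ is given the image of $S$ as its generating set, so it inherits any upper bound on $|B(R)|$.
Balls for another generating set $T$ are denoted $B_T(R)$.

A subgroup is {\em $\rho$-small} if it is non-trivial and contained in $B(\rho)$.
It is {\em $\rho$-elementary} if it is $\rho$-small, or if it is abelian and contains a non-trivial element of $B(\rho)$.
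In an abelian group, a {\em signed sum} is a linear combination with coefficients in $\{0,\pm1\}$.

We use four classical results. A product of $k$ abelian normal subgroups is nilpotent of class at most $k$ (Fitting).
If the center of a group has finite index, then its commutator subgroup is finite (Schur).
A finite subgroup of $GL_h(\Z)$ has order at most $(2h)!$ (Minkowski).
If $N$ has index $I$ in $G$, then every $g\in N$ is a product of at most $|g|$ elements of $N\cap B(2I)$ (Schreier).

\subsection{Normal closures}

In this subsection $|B(R)|\leq2^K$, where $K$ is a sufficiently large integer and $R\geq K^{10}$.
The arguments go back to Milnor \cite{Milnor}. Quantitative versions appear in \cite{ST,EMST}.

\begin{fact}\label{fact:cube}
Let $g_1,\ldots,g_k\in B(R/(K+1))$. Suppose that no $g_i$ lies in the subgroup generated by its predecessors, or that
the $g_i$ commute and none is a signed sum of its predecessors. Then $k\leq K$.
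\end{fact}

Otherwise the products $g_1^{\epsilon_1}\cdots g_{K+1}^{\epsilon_{K+1}}$ with $\epsilon_i\in\{0,1\}$ would be $2^{K+1}$ distinct elements of $B(R)$.

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item If $|y|\leq R/K^2$, then the normal closure of $y$ is generated by at most $K$ conjugates $y^x$ with $|x|\leq K$.
If it is not abelian, then $[y,y^x]\neq e$ for some $|x|\leq K$.
\item Let $V\nsg\Gamma\nsg G$ and $K\leq\rho\leq R/K^5$. If $V$ is $\rho$-small, then its normal closure in $G$ is $K^2\rho$-small.
If $V$ is $\rho$-elementary, then $\Gamma$ contains a $K^3\rho$-elementary normal subgroup of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with $x_1=e$. If $\langle y^{x_1},\ldots,y^{x_i}\rangle$ is not normal, it omits some $y^{x_js}$ with $s\in S$, and we put $x_{i+1}=x_js$.
By Fact \ref{fact:cube}, this stops with $i\leq K$. If $y$ commutes with these generators, it lies in the center of its normal closure.
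That center is normal in $G$, so it is the whole closure.

(2) Suppose that $V$ is $\rho$-small. As in (1), choose $x_i$ with $|x_i|<i$ so that the subgroups $V^{x_1}\cdots V^{x_i}$ strictly increase,
until one is normal in $G$. The $i$th has at least $2^i$ elements and lies in $B(i(\rho+2i))$. So we stop with $i\leq K$, inside $B(K^2\rho)$.

Now suppose that $V$ is abelian and $e\neq y_0\in V\cap B(\rho)$. By (1) and Fitting's theorem, the normal closure $H\leq\Gamma$ of $y_0$ is nilpotent
of class at most $K$. Hence its $i$th derived subgroup is trivial when $2^i>K$. As long as the normal closure of $y_i$ is not abelian,
choose $y_{i+1}=[y_i,y_i^x]\neq e$ with $|x|\leq K$. Then $y_i$ lies in the $i$th derived subgroup of $H$, and $|y_i|\leq4^i(\rho+2K)$.
So we stop with $2^i\leq K$, at an element of length at most $K^3\rho$ whose normal closure is abelian.
\end{proof}

\subsection{Laplacians, random walks, and martingales}

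Let $G$ act on $\ell^2(G)$ by $[\pi(g)f](x)=f(xg)$. The Laplacian is $\Delta=I-\E\,\pi(s)$, where $s$ is uniform in $S$. Thus
$\E\|\pi(s)f-f\|^2=2\langle\Delta f,f\rangle$. The simple random walk $X_j=s_1\cdots s_j$ satisfies the Carne--Varopoulos inequality \cite{Carne},
\begin{equation}\label{eq:CV}
\Pr[X_j=x]\leq2\exp(-|x|^2/2j).
\end{equation}
The following estimate is standard.

\begin{lemma}\label{lem:test}
Suppose that $|B(D)|\leq2^K$, that $G$ has an element of length at least $D$, and that $D\geq3k(K+1)$.
Then the spectral subspace of $\Delta$ for the interval $[0,O(kK/D)^2]$ has dimension at least $k$.
\end{lemma}

\begin{proof}
Let $w=\lfloor D/(3k(K+1))\rfloor$. Some $j\in\{0,\ldots,K\}$ has $|B((j+1)w)|\leq2|B(jw)|$. The function
$f(x)=\min(1,(j+1-|x|/w)_+)$ then satisfies $\langle\Delta f,f\rangle\leq\|f\|^2/w^2$.
Along a geodesic we can place $k$ left translates of $f$ whose supports are disjoint and non-adjacent. Apply the min-max principle.
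\end{proof}

The next lemma says that a martingale whose steps use $q$ dimensions can visit many places.

\begin{lemma}\label{lem:mart}
Let $\beta\geq256$, $0<q\leq\beta$ and $W\geq\beta^5$. Let $Y_0=0,Y_1,\ldots$ be a martingale in a real Hilbert space, with each $Y_j$ taking finitely many values.
Suppose that, conditionally on the past, every increment $Z$ satisfies
$$
\|Z\|\leq\beta,\qquad\E\|Z\|^2\geq1,\qquad\E\langle Z,v\rangle^2\leq\|v\|^2/q\quad\textrm{for all }v.
$$
Then the possible values of $Y_j$, for $j\leq W^2$, include at least $W^{q/40}$ points at mutual distance more than $\beta^2$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be a maximal set of such points. Let $\tau$ be the first time that $\|Y_j\|\geq W/4$, or $\lfloor W^2\rfloor$ if that is smaller.
Since $\E\tau\leq\E\|Y_\tau\|^2\leq W^2/4$, we have $\|Y_\tau\|\geq W/4$ with probability at least $1/2$.
Along one such trajectory the norms are $\beta$-dense in $[0,W/4]$. Hence $|\mathcal N|\geq W/(16\beta^2)\geq W^{1/2}$, which settles the case $q\leq20$.

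Otherwise put $p=q/20$. Fix $y$, and let $f(z)=(\|z-y\|^2+\beta^4)^{-p}$. We claim that $f(Y_j)$ is a supermartingale.
Condition on the past, and write $d=\|Y_j-y\|^2+\beta^4$ and $\sigma=\E\|Z\|^2\geq1$. Then
$$
f(Y_j+Z)=f(Y_j)(1+u)^{-p},\qquad u=\frac{2\langle Y_j-y,Z\rangle+\|Z\|^2}{d}.
$$
We have $|u|\leq2/\beta$, so $(p+2)|u|\leq0.3$, and Taylor's theorem gives $(1+u)^{-p}\leq1-pu+p(p+1)u^2$. Also
$$
\E u=\frac\sigma d,\qquad \E u^2\leq\frac{8\|Y_j-y\|^2/q+2\beta^2\sigma}{d^2}\leq\frac{10\sigma}{qd}.
$$
As $p+1\leq q/10$, the claim follows. For $\|y\|\geq W/8$, optional stopping now yields
$$\Pr\left[\|Y_\tau-y\|\leq\beta^2\right]\leq(128\beta^4/W^2)^p\leq W^{-p}.$$
When $\|Y_\tau\|\geq W/4$, the point $Y_\tau$ is within $\beta^2$ of some $y\in\mathcal N$ with $\|y\|\geq W/8$. Therefore $|\mathcal N|\geq W^p/2\geq W^{q/40}$.
\end{proof}

\section{Elementary normal subgroups}\label{sec:elem}

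For an integer $K\geq2$, let $R_K=2^{C_0\sqrt K\log^2K}$. This section is devoted to the following result.

\begin{theorem}\label{thm:elem}
If the absolute constant $C_0$ is large enough, then every non-trivial group with $|B(R_K)|\leq2^K$ has an $R_K$-elementary normal subgroup.
\end{theorem}

Fix $K$ and write $R=R_K$. If $G=B(R)$, then $G$ is itself $R$-small. Otherwise $R<|B(R)|\leq2^K$, which forces $K\geq C_0$.
So throughout this section we assume that $R\leq2^K$ and that $K$ is as large as needed. Implied constants do not depend on $C_0$. Set
$$
\gamma=10^{-4},\qquad W=R^{\gamma/\log K},\qquad a_*=\lceil\log K\rceil.
$$
Note that $W$ exceeds any fixed power of $K$, and that $W^{8a_*}\leq R^{9\gamma}$.

Let $\Gamma$ be a group with symmetric generating set $T$. We call $(\Gamma,T,\mu)$ {\em admissible} if
$$
|T|\leq2K,\qquad|B_T(R^{1/2})|\leq2^K,\qquad\Gamma\neq B_T(R^{1/2}),\qquad R^\gamma\leq\mu\leq R^{2\gamma}.
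$$
To such a triple we attach the scales $\mu_a=\mu W^{8a}\leq R^{11\gamma}$ and $n_a=\mu_aW^3$, for $0\leq a\leq a_*$.
In Lemmas \ref{lem:rep} and \ref{lem:descent}, lengths, random walks and the Laplacian refer to $T$.

\subsection{An approximate representation}

\begin{lemma}\label{lem:rep}
Let $(\Gamma,T,\mu)$ be admissible. There are integers $0\leq a<a_*$ and $r\geq1$ such that, with $n=n_a$ and $\delta=K^3/(nW^5)$,
some map $A:B_T(n)\to\R^{(r+1)\times(r+1)}$ has the following properties in the operator norm.
\begin{enumerate}
\item $A(e)=I$, $\|A(g)\|\leq2$, and $\|A(gh)-A(g)A(h)\|\leq2|g|\delta$ whenever $g,h,gh\in B_T(n)$.
\item At least $W^{r/640}$ elements of $B_T(n/2)$ have images at mutual distance at least $W^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $\Delta$ on the real space $\ell^2(\Gamma)$ has dimension at most one. By Lemma \ref{lem:test} with $k=2$, there is a vector $\xi$
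with spectrum in $[0,O(K^2/R)]$ and $\langle\Delta\xi,\xi\rangle=1/2$. Put $b(g)=\pi(g)\xi-\xi$. Then
$$
b(gh)=b(g)+\pi(g)b(h),\qquad\E\|b(s)\|^2=1,\qquad\|b(g)\|\leq K|g|,
$$
and $\bar b=\E\,b(s)=-\Delta\xi$ has norm $\eta=O(KR^{-1/2})$.

Let $Q=\E\,b(s)\otimes b(s)$, a positive operator of trace one, and let $\Phi(X)=\E\,\pi(s)X\pi(s)^*$.
Given $1\leq m\leq R^{11\gamma}$, put $t=m^2$, and let $\tau$ be independent of the walk, with $\Pr[\tau=j]=t^j/(t+1)^{j+1}$ for $j\geq0$.
The operator $Q_m=\E\,\Phi^\tau(Q)$ is positive, has trace one, and satisfies
\begin{equation}\label{eq:resolvent}
Q=Q_m+m^2\big(Q_m-\Phi(Q_m)\big).
\end{equation}
We write $\|\cdot\|_1$ for the trace norm.

\begin{claim}\label{claim:step}
There is a random element $g\in B_T(K^2m)$ for which each of
$$
\|\E\,b(g)\|,\qquad\|\E\,b(g)\otimes b(g)-m^2Q_m\|_1,\qquad\|\E\,\pi(g)Q\pi(g)^*-Q_m\|_1
$$
is at most $R^{-1/3}$.
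\end{claim}

\begin{proof}
First consider $X_\tau$, for which the third quantity is zero. The vector $b(X_\tau)$ differs by at most $\tau\eta$ from the stopped martingale
$\sum_{j<\tau}\pi(X_j)(b(s_{j+1})-\bar b)$. This martingale has mean zero and covariance
$\sum_j\Pr[\tau>j]\,\Phi^j(Q-\bar b\otimes\bar b)$. Since $\Pr[\tau>j]=t\Pr[\tau=j]$, the covariance is within $t\eta^2$ of $tQ_m$.
As $\E\tau^2=O(t^2)$, the first two quantities are $O(t^2\eta)\leq R^{-1/3}/2$.

Next, $\Pr[\tau>K^2t]\leq\exp(-K^2/2)$. For $j\leq K^2t\leq R^{1/2}$, the walk has at most $2^K$ possible positions, so \eqref{eq:CV} gives
$\Pr[|X_j|>K^2m]\leq2^{K+1}\exp(-K^2/2)$. Let $g=X_\tau$ if $|X_\tau|\leq K^2m$, and $g=e$ otherwise. The second case has probability at most $\exp(-K^2/3)$.
Using $\|b(X_\tau)\|\leq K\tau$ and Cauchy--Schwarz, the three quantities change by $O(K^2t^2\exp(-K^2/6))$. This is negligible because $R\leq2^K$.
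\end{proof}

\begin{claim}\label{claim:spread}
Let $P$ be an orthogonal projection with $\|P\pi(s)-\pi(s)P\|\leq1/(mW^7)$ for all $s\in T$, and with $\theta=\tr(PQ)\geq1/K$.
Let $\nu=\max(\|Q_m\|,1/K)$. Then at least $W^{\theta/(160\nu)}$ elements of $B_T(mW^3/2)$ have images under $Pb$ at mutual distance at least $m$.
\end{claim}

\begin{proof}
Let $g_1,g_2,\ldots$ be independent copies of $g$, and $x_j=g_1\cdots g_j$. For $j\leq W^2$ we have $|x_j|\leq mW^3/2$, and the martingale
$$
Y_j=\sum_{i\leq j}P\pi(x_{i-1})\big(b(g_i)-\E\,b(g)\big)
$$
is within distance $1$ of $Pb(x_j)$. Its increments have norm at most $2K^3m$.
Given $x_{j-1}=x$, the covariance of the next increment is within $2R^{-1/3}$, in trace norm, of $m^2P\pi(x)Q_m\pi(x)^*P$.
So its operator norm is at most $2m^2\nu$. Moreover,
$$
\tr\big(P\pi(x)Q_m\pi(x)^*\big)\geq\E\tr\big(\pi(xg)^*P\pi(xg)\,Q\big)-R^{-1/3}\geq\theta-W^{-4}-R^{-1/3},
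$$
since $|xg|\leq mW^3$. Thus its trace is at least $m^2\theta/2$.
Apply Lemma \ref{lem:mart} to $Y_j/(m\sqrt{\theta/2})$, with $\beta=K^4$ and $q=\theta/(4\nu)$, and note that $K^8m\sqrt{\theta/2}-2\geq m$.
\end{proof}

We return to the lemma. Put $\nu_a=\|Q_{\mu_a}\|\leq1$. If $\nu_a\leq1/K$, then Claim \ref{claim:spread} with $P=I$ gives
$W^{K/160}>2^K$ elements of $B_T(R^{1/2})$, which is impossible. So all $\nu_a$ exceed $1/K$, and some $a<a_*$ has $\nu_{a+1}\geq\nu_a/2$.

Write $Q'=Q_{\mu_{a+1}}$. At most $2K$ eigenvalues of $Q'$ are at least $\nu_{a+1}/2$. Hence some open subinterval of $(\nu_{a+1}/2,\nu_{a+1})$,
of length at least $1/(4K^2)$, contains no eigenvalue. Let $P$ be the spectral projection onto the eigenvalues above this gap, and let $r\geq1$ be its rank.

By \eqref{eq:resolvent},
$$
\E\|Q'\pi(s)-\pi(s)Q'\|_{\HS}^2=2\langle Q'-\Phi(Q'),Q'\rangle_{\HS}=\frac{2\langle Q-Q',Q'\rangle_{\HS}}{\mu_{a+1}^2}\leq\frac2{\mu_{a+1}^2}.
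$$
In an eigenbasis of $Q'$, each entry of $P\pi(s)-\pi(s)P$ is at most $4K^2$ times the corresponding entry of $Q'\pi(s)-\pi(s)Q'$ in absolute value.
Since $|T|\leq2K$, for every $s\in T$ we get
\begin{equation}\label{eq:almostinv}
\|P\pi(s)-\pi(s)P\|\leq8K^{5/2}/\mu_{a+1}\leq\delta\leq1/(\mu_aW^7).
\end{equation}
Among all projections of rank $r$, the projection $P$ maximizes $\tr(PQ')$. Therefore $\tr(P\,\Phi(Q'))\leq\tr(PQ')$, and \eqref{eq:resolvent} gives the maximum principle
$$
\tr(PQ)\geq\tr(PQ')\geq\max(\nu_{a+1},\,r\nu_{a+1}/2)\geq\max(1/K,\,r\nu_a/4).
$$
By Claim \ref{claim:spread} with $m=\mu_a$, at least $W^{r/640}$ elements of $B_T(n/2)$ have $\mu_a$-separated images under $Pb$.

Finally, on $(\operatorname{im}P)\oplus\R$ define
$$
A(g)=\begin{pmatrix}P\pi(g)P&Pb(g)/(Kn)\\0&1\end{pmatrix}.
$$
Property (2) holds because $\mu_a/(Kn)\geq W^{-4}$. The non-zero blocks of $A(gh)-A(g)A(h)$ are $P\pi(g)(I-P)\pi(h)P$ and $P\pi(g)(I-P)b(h)/(Kn)$.
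Since $\|P\pi(g)(I-P)\|\leq|g|\delta$ by \eqref{eq:almostinv}, property (1) follows.
\end{proof}

\subsection{Passing to a subgroup of smaller growth}

\begin{lemma}\label{lem:descent}
Assume that Theorem \ref{thm:elem} holds for all smaller values of $K$. Let $(\Gamma,T,\mu)$ be admissible, and suppose that $\Gamma$ has no
$R^{1/2}$-elementary normal subgroup. Then there are $a<a_*$, $r\geq1$, $\ell\geq1$, and a non-trivial subgroup $\Gamma^+\nsg\Gamma$
with a symmetric generating set $T^+\subseteq B_T(\ell)$, such that $|T^+|\leq2K$,
$$
\log\ell=O(C_0r\log^2K),\qquad\textrm{and}\qquad|B_T(n_a)|\geq W^{r/640}\,|B_{T^+}(n_a/2\ell)|.
$$
\end{lemma}

\begin{proof}
Take $a,r,n,\delta,A$ from Lemma \ref{lem:rep}. Since $W^{r/640}\leq2^K$, we have $r=O(\sqrt K/(C_0\log K))$. Put
$$K'=12(r+1)^2<K,\qquad\rho=R_{K'},\qquad\ell=K^4\rho.$$
Then $\log\ell=O(C_0r\log^2K)=O(\sqrt K\log K)$, so $10\ell\leq R^\gamma\leq n$. Write $\epsilon(g)=\|A(g)-I\|$.

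The group $\Gamma$ has no $\rho$-elementary normal subgroup, so the inductive hypothesis gives $|B_T(\rho)|>2^{K'}$.
The matrices of norm at most $2$ are covered by $4001^{(r+1)^2}\leq2^{K'}$ balls of radius $1/1000$.
Hence there are distinct $g,h\in B_T(\rho)$ with $\|A(g)-A(h)\|\leq1/500$. The element $y_0=g^{-1}h\neq e$ satisfies
$\epsilon(y_0)\leq1/250+O(\rho\delta)\leq1/200$.

For $x,y,z\in B_T(\ell)$, property (1) shows that, up to errors $O(\ell\delta)$,
$$
A(y^x)-I=A(x^{-1})(A(y)-I)A(x),\qquad A([y,z])-I=A((zy)^{-1})\big(A(y)A(z)-A(z)A(y)\big).
$$
Consequently $\epsilon(y^x)\leq4\epsilon(y)+O(\ell\delta)$ and $\epsilon([y,z])\leq4\epsilon(y)\epsilon(z)+O(\ell\delta)$.

No non-trivial element of $B_T(\ell)$ has an abelian normal closure. By Lemma \ref{lem:closure}(1), we can therefore choose
$y_{i+1}=[y_i,y_i^{x_i}]\neq e$ with $|x_i|\leq K$, for $i<a_*$. These elements have length at most $4^{a_*}(2\rho+2K)\leq\ell-2K$, and
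$\epsilon(y_{i+1})\leq16\epsilon(y_i)^2+O(\ell\delta)$. By induction, $\epsilon(y_i)\leq2^{-2^i}/100+O(\ell\delta)$.
As $2^{-K}\leq1/R\leq\delta$, the last element $y=y_{a_*}$ has $\epsilon(y)=O(\ell\delta)$.

Let $\Gamma^+$ be the normal closure of $y$. Let $T^+$ consist of the conjugates given by Lemma \ref{lem:closure}(1) and their inverses,
so that $\epsilon(z)=O(\ell\delta)$ for $z\in T^+$. Multiplying on the left by one such $z$ changes the value of $A$ by $O(\ell\delta)$.
Hence $\epsilon(h)=O(n\delta)$ for all $h\in B_{T^+}(n/2\ell)$. For such $h$, and $x\in B_T(n/2)$,
$$
\|A(xh)-A(x)\|=O(n\delta)=O(K^3W^{-5})<W^{-4}/2.
$$
So the elements in property (2) give $W^{r/640}$ disjoint translates of $B_{T^+}(n/2\ell)$ inside $B_T(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elem}]
We use induction on $K$, and suppose that $G$ has no $R$-elementary normal subgroup.
We construct non-trivial groups $\Gamma_0\trianglerighteq\Gamma_1\trianglerighteq\cdots$, symmetric generating sets $T_i$ of size at most $2K$,
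and numbers $\kappa_i\leq R^\gamma$, such that
\begin{equation}\label{eq:invariant}
|B_{T_i}(R/\kappa_i)|\leq2^K,\quad\textrm{and $(\Gamma_i,T_i)$ has no $(R/\kappa_i)$-elementary normal subgroup.}
\end{equation}
Let $\Gamma_0$ be the normal closure of a non-trivial element of $S$. By Lemma \ref{lem:closure}, we may take $T_0\subseteq B(K^2)$ and $\kappa_0=K^7$.

Given \eqref{eq:invariant}, the triple $(\Gamma_i,T_i,R^{2\gamma}/\kappa_i)$ is admissible. Lemma \ref{lem:descent} provides $r_i,\ell_i,\Gamma_{i+1}$ and $T_{i+1}$.
Put $\kappa_{i+1}=K^5\ell_i\kappa_i$. Lemma \ref{lem:closure}(2), applied in $\Gamma_i$, gives \eqref{eq:invariant} for $i+1$.

It remains to check that $\kappa_{i+1}\leq R^\gamma$. Consider
$$
\Psi_i=\sum_{a<a_*}\log\left|B_{T_i}\big(R^{2\gamma}W^{8a+3}/\kappa_i\big)\right|.
$$
No summand increases when we pass from $i$ to $i+1$, and one of them decreases by at least $r_i\log W/640$. Since $0\leq\Psi_{i+1}$ and $\Psi_0\leq Ka_*$,
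\begin{equation}\label{eq:sumr}
r_0+\cdots+r_i\leq\frac{640Ka_*}{\log W}=O(\sqrt K/C_0).
\end{equation}
It follows that
$$\log\kappa_{i+1}=O(\log K)+O(C_0\log^2K)(r_0+\cdots+r_i)=O(\sqrt K\log^2K),$$
with an implied constant independent of $C_0$. For large $C_0$, this is at most $\gamma\log R$.
The construction therefore continues forever. As every $r_i\geq1$, this contradicts \eqref{eq:sumr}.
\end{proof}

Part (2) of Corollary \ref{cor:gap} is the case $K=\lceil\log|G|\rceil$ of Theorem \ref{thm:elem}.

\section{From abelian subgroups to nilpotence}\label{sec:nil}

In this section $G,R,L$ are as in Theorem \ref{thm:main}, and $K=\lceil L\log R\rceil$. Writing $\log R=uL\log^4(2L)$ with $u\geq C$, we have
$\log K=O(\log u\cdot\log(2L))$. So if $C$ is large enough, then $K$ is large and
\begin{equation}\label{eq:room}
R_K\leq R^{1/1000},\qquad K^{O(L)}\leq R^{1/1000},
\end{equation}
for any implied constant fixed in advance. The two lemmas below apply equally to quotients of $G$.

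The first shows that a subgroup of bounded index acts unipotently on a large part of an abelian normal subgroup.
It uses the familiar observation that a lattice has few short vectors.

\begin{lemma}\label{lem:lattice}
Let $V\nsg G$ be abelian. Suppose that $V$ contains a non-trivial element $v\in B(R^{1/100})$, and has no $R^{1/5}$-small subgroup.
Then there are an integer $1\leq h\leq11L$ and normal subgroups $V_1\leq V$ and $N_1$ of $G$ such that
$$
[G:N_1]\leq(2h)!,\qquad[V_1,\underbrace{N_1,\ldots,N_1}_h]=1,\qquad|V_1\cap B(R^{1/5})|\geq R^{h/11}.
$$
\end{lemma}

\begin{proof}
Write $V$ additively. Start with $v_1=v$, and as long as some $v_i^s$ with $s\in S$ is not a signed sum of the current list, append it.
By Fact \ref{fact:cube} we end with $v_1,\ldots,v_k$, where $k\leq K$. These generate a normal subgroup $V_1$. For $j\leq R^{1/100}$, let
$$X_j=\{v_i^x:i\leq k,\ |x|\leq j\}\subseteq B(\ell),\qquad\ell=4R^{1/100}.$$
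Put $\rho=R^{1/10}$. A {\em relation} is a vector in $\Z^{X_j}$ that evaluates to $0$ in $V$, and it is {\em short} if its $\ell_1$ norm is at most $\rho$.
Let $\Lambda_j$ be the set of integer vectors in the real span of the short relations, and let $Y_j=\Z^{X_j}/\Lambda_j$, a free abelian group.

We first check that $\Lambda_j$ consists of relations. By Fact \ref{fact:cube}, all elements of $X_j$ are signed sums of a fixed subset of size at most $K$.
Substituting these sums changes a vector by a combination of short relations, and multiplies its norm by at most $K$.
It carries $\Lambda_j$ into the real span of at most $K$ relations of norm at most $K\rho$. Subtracting integer multiples of these,
we reduce any element of $\Lambda_j$ to norm at most $K^2\rho$. So the image of $\Lambda_j$ is a subgroup of $V$ inside $B(K^2\rho\ell)\subseteq B(R^{1/5})$, and is trivial.

Thus $Y_j$ maps onto $V_1$, and its rank satisfies $1\leq h_j\leq K$. Take $h_j$ elements of $X_j$ which are independent in $Y_j$.
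Their combinations with integer coefficients in $[0,\rho/K]$ are distinct in $V$, because a coincidence would be a short relation. Hence
$$
R^L\geq|V_1\cap B(R^{1/5})|\geq(\rho/K)^{h_j}\geq R^{h_j/11}.
$$

The inclusion $X_j\subseteq X_{j+1}$ induces a map $Y_j\to Y_{j+1}$. It is onto, since $v_i^{sx}$ is a signed sum of $v_1^x,\ldots,v_k^x$.
Put $p=\lceil(2K+3)^{11L}\rceil$ and $J=(K+1)p$. The ranks are non-increasing and lie in $[1,11L]$, so they have a constant value $h$ on some interval
$[j_0,j_0+J]$ with $j_0\leq11LJ$. By \eqref{eq:room}, $j_0+J\leq R^{1/100}$. On this interval we identify all the $Y_j$ with one lattice $Y\cong\Z^h$.
Conjugation by $s\in S$ maps $X_j$ to $X_{j+1}$, preserves short relations, and commutes with the inclusions.
It therefore defines an automorphism of $Y$, whose inverse is defined by $s^{-1}$. So the free group on $S$ acts on $Y$, and the map $Y\to V_1$ is equivariant.

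Let $\mathcal K_j\subseteq Y\otimes\R$ be the convex hull of $\pm X_j$. We claim that $\mathcal K_{j+p}\subseteq(K+1)\mathcal K_j$ for some $j_0\leq j\leq j_0+J-p$.
If not, choose $u_i\in X_{j_0+ip}$ outside $(K+1)\mathcal K_{j_0+(i-1)p}$, for $i=1,\ldots,K+1$. No $u_i$ is a signed sum of its predecessors in $Y$.
The same is then true in $V$, since such a relation would be short. This contradicts Fact \ref{fact:cube}.

In the norm with unit ball $\mathcal K_j$, every word of length at most $p$ acts with operator norm at most $K+1$.
Let $y$ be a shortest non-zero vector of $Y$. By volume comparison, at most $(2K+3)^h\leq p$ lattice vectors have norm at most $(K+1)\|y\|$.
So $y$ has at most $p$ images under words of length at most $p$, and its orbit is finite.
The lattice points in the real span of this orbit form an invariant sublattice, on which the action factors through a finite group.
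Repeat the argument in the quotient lattice, with the quotient norm.

We obtain an invariant flag in $Y$, of length at most $h$, such that the action on the direct sum of the successive quotients has finite image in $GL_h(\Z)$.
The kernel of this action has index at most $(2h)!$ by Minkowski's theorem. Let $N_1$ be its image in $G$.
\end{proof}

The second lemma lets us factor out a center without creating small normal subgroups. The use of characters to count commutators follows Gallagher \cite{Gallagher}.

\begin{lemma}\label{lem:center}
Let $K\leq\rho\leq R^{1/2}$, and let $N\nsg G$ be generated by $N\cap B(\rho)$. If $N$ contains no $K^3\rho$-small normal subgroup of $G$,
then $N/Z(N)$ contains no $\rho$-small normal subgroup of $G/Z(N)$.
\end{lemma}

\begin{proof}
Suppose that $H/Z(N)$ is such a subgroup. Then $H=(H\cap B(\rho))Z(N)$, so every commutator of two elements of $H$ has length at most $4\rho$.
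By Schur's theorem, $H'=[H,H]$ is finite. The group generated by $H\cap B(\rho)$ has the same commutators as $H$, and it has a torsion-free central subgroup
of finite index. Factoring this out, we get a finite group $\bar H$ whose commutator subgroup we identify with $H'$.

Let $\nu$ be the law of the commutator of two independent uniform elements of $\bar H$, and let $\upsilon$ be the uniform measure on $H'$.
By Schur's lemma, $\nu$ acts as the scalar $d^{-2}$ in an irreducible representation of dimension $d$. The measure $\upsilon$ acts as $1$ if $d=1$, and as $0$ otherwise.
Hence $\|\nu^{*n}-\upsilon\|_2\leq4^{-n}$. Take $n=K+2$. The support of $\nu^{*n}$ lies in $B(4n\rho)$, so it has at most $2^K$ elements.
If $|H'|>2^{K+1}$, then Cauchy--Schwarz on this support gives $\|\nu^{*n}-\upsilon\|_2\geq2^{-K/2-1}$, a contradiction.
So $|H'|<4^n$, and $\nu^{*n}$ is positive on all of $H'$. Thus $H'\subseteq B(4n\rho)$. Being normal in $G$, it is trivial.

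Now $H$ is abelian, and some $g\in N\cap B(\rho)$ fails to centralize it. The map $x\mapsto[x,g]$ is an endomorphism of $H$ which kills $Z(N)$,
so its image is a $4\rho$-small subgroup of $H$. By Lemma \ref{lem:closure}(2), $H$ contains a $4K^2\rho$-small normal subgroup of $G$, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Factor out $R^{1/3}$-small normal subgroups one after another. After $i$ steps the kernel has at least $2^i$ elements and lies in $B(iR^{1/3})$.
So this stops with a kernel $F\subseteq B(KR^{1/3})\subseteq B(R^{1/2})$. Replacing $G$ by $G/F$, we assume that $G$ has no $R^{1/3}$-small normal subgroup.

We maintain normal subgroups $Z\leq N$ of $G$ and an integer $s\geq0$ with the following properties.
\begin{enumerate}
\item[(a)] $[G:N]\leq(2s)!$ and $Z\leq Z_s(N)$.
\item[(b)] $N/Z$ contains no $R^{1/3}K^{-3s}$-small normal subgroup of $G/Z$.
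\item[(c)] The ball of radius $R-sR^{1/5}$ in $G/Z$ has at most $R^{L-s/11}$ elements.
\end{enumerate}
Initially $Z=1$, $N=G$ and $s=0$. By (c), $s\leq11L$. Hence the theorem is proved once $Z=N$.

Suppose that $Z\neq N$, and work in $G/Z$. By (a), \eqref{eq:room} and Schreier's lemma, $N/Z$ is generated by elements of length at most $R^{1/1000}$.
Applying Theorem \ref{thm:elem} with these generators, we find an $R^{1/500}$-elementary normal subgroup of $N/Z$.
By Lemma \ref{lem:closure}(2), $N/Z$ contains an $R^{1/100}$-elementary subgroup $V$ which is normal in $G/Z$.
The radius in (b) is at least $R^{1/4}$, so $V$ is abelian. By Lemma \ref{lem:closure}(2) again, $V$ has no $R^{1/5}$-small subgroup.

Take $h,V_1,N_1$ from Lemma \ref{lem:lattice}, and define
$$
N^+/Z=\big((N/Z)\cap N_1\big)V_1,\qquad Z^+/Z=Z_h(N^+/Z),\qquad s^+=s+h.
$$
Then (a) holds, since $(2s)!\,(2h)!\leq(2s+2h)!$. The group $N^+$ is again generated by elements of length at most $R^{1/1000}$,
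so (b) follows from $h$ applications of Lemma \ref{lem:center}. Finally $V_1\leq Z^+/Z$, because $V_1$ is abelian and $[V_1,N_1,\ldots,N_1]=1$.
Thus $Z^+/Z$ has at least $R^{h/11}$ elements of length at most $R^{1/5}$. Multiplying these by coset representatives of length at most $R-s^+R^{1/5}$ gives (c).
Since $s$ increases at each step, the process ends.
\end{proof}

Part (1) of Corollary \ref{cor:gap} follows on taking $R=n$ and $L=O(\varepsilon\log n/(\log\log n)^4)$, since the centralizer of $F$ in $N$ is nilpotent and has finite index.

\section{Applications to finite groups}

In Sections \ref{sec:cyclic} and \ref{sec:mult} we take $R=D$ and $K=\lceil L\log D\rceil$, so that \eqref{eq:room} is available.

\subsection{Cyclic quotients}\label{sec:cyclic}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $F_0\leq N$ be given by Theorem \ref{thm:main}, and put $I=[G:N]$. Let $N/F_0=\gamma_1\geq\gamma_2\geq\cdots$ be the lower central series.
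By Schreier's lemma and Fact \ref{fact:cube}, there are $x_1,\ldots,x_k\in N\cap B(2I)$, with $k\leq K$, such that every element of $\gamma_1/\gamma_2$
has the form $\sum a_jx_j$ with $|a_j|\leq D$. By Fact \ref{fact:cube}, each $\gamma_i/\gamma_{i+1}$ is generated by at most $K$ iterated commutators $u$,
of length at most $\ell=2^{O(L)}I$.

Commutation is bilinear on $\gamma_i/\gamma_{i+1}\times\gamma_1/\gamma_2$. So every element of $\gamma_{i+1}/\gamma_{i+2}$ is a sum of at most $K^2$ terms
$a[u,x_j]$ with $|a|\leq D$. Write $|a|=a'w+a''$, where $w=\lceil\sqrt D\rceil$ and $0\leq a',a''\leq w$. Up to sign, the term equals $[u^w,x_j^{a'}]+[u,x_j^{a''}]$,
which has length $O(\ell\sqrt D)$. Summing over $i$, we see that $F=F_0[N,N]$ lies in $B(O(LK^2\ell\sqrt D))\subseteq B(D^{2/3})$.

Let $M$ be the exponent of the abelian group $N/F$, which then maps onto $\Z_M$. Choose a maximal subfamily $z_1,\ldots,z_h$ of the $x_j$ for which the sums $\sum a_iz_i$
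with $0\leq a_i\leq\sqrt D$ are distinct in $N/F$. Then $D^{h/2}\leq|G|$, so $h\leq2L$. By maximality, every $x_j$ has a multiple $ax_j\in\langle z_1,\ldots,z_h\rangle$
with $1\leq a\leq\sqrt D$. Therefore
$$
D\leq I+D^{2/3}+2I\big(2LM+K\sqrt D\big),
$$
and $M\geq D/(8LI)$. For the last assertion, induce a character of order $M$ from $N$ to $G$.
\end{proof}

To see that the index is optimal, let $G=\Z_p^n\rtimes H$, where $H$ is the group of signed permutation matrices and $p$ is a large prime.
With the generators $H\cup\{\pm e_1\}$, we have $D\geq(p-1)/2$ and $|G|\leq D^{n+1}$. If a normal subgroup $N$ is not contained in $\Z_p^n$, then
$[N,\Z_p^n]=\Z_p^n$ by irreducibility. In that case $\Z_p^n\leq[N,N]$, and $N$ has no cyclic quotient larger than $|H|$.
So the subgroup in Theorem \ref{thm:finite} has index at least $2^nn!$.

\subsection{Eigenvalue multiplicity}\label{sec:mult}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
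For $k>D^{1/100}$ we have $m_k\leq|G|\leq k^{100L}$. In the doubling case, $|S|\leq c\leq D^{1/100}$. So it suffices to prove the first assertion.
Let $F,N$ be as in Theorem \ref{thm:finite}, and put $I=[G:N]\leq D^{1/1000}$. We use complex functions, with norms normalized as averages.

Write $\lambda=\lambda_k>0$. By Lemma \ref{lem:test}, $\eta=\sqrt{2|S|\lambda}\leq D^{-0.9}$. Every $f$ in the $\lambda$-eigenspace satisfies
$\|\pi(s)f-f\|\leq\eta\|f\|$ for all $s\in S$. The projection $\Pi=\E_{g\in F}\,\pi(g)$ commutes with $\Delta$, and $\|f-\Pi f\|\leq D^{2/3}\eta\|f\|$ on the eigenspace.
As $D^{2/3}\eta<1$, it is the identity there. Hence the eigenspace is the sum of its intersections with the mutually orthogonal $\Delta$-invariant spaces
$$
\mathcal H_\chi=\{f:f(nx)=\chi(n)f(x)\textrm{ for all }n\in N,\ x\in G\},
$$
where $\chi$ ranges over the characters of $N/F$.

Let $f\in\mathcal H_\chi$ be a unit $\lambda$-eigenfunction. The quantities $|f(x)|$ and $|f(xs)-f(x)|$ depend on $x$ only through $Nx$.
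So $|f(xs)-f(x)|\leq\sqrt I\eta$, and $|f|$ is everywhere within $I^{3/2}\eta<0.1$ of $1$. In particular $f(e)\neq0$, so each intersection has dimension at most one.
Thus $m_k=|\mathcal X|$, where $\mathcal X$ is the set of characters that occur.

For $\chi\in\mathcal X$, with unit eigenfunction $f_\chi$, define a real $1$-form on the coset graph $N\backslash G$ by
$$
\omega_\chi(Nx,s)=\arg\big(f_\chi(xs)/f_\chi(x)\big).
$$
Then $|\omega_\chi(Nx,s)|\leq2|f_\chi(xs)-f_\chi(x)|$. Hence $\|\omega_\chi\|_\infty\leq2\sqrt I\eta$ and $\|\omega_\chi\|^2\leq8\lambda$.
Let $\Omega$ be the span of these forms modulo the gradients $\nabla\psi(Nx,s)=\psi(Nxs)-\psi(Nx)$, with the quotient norm.

We claim that $\dim\Omega\leq2L$. A form is a gradient exactly when its sums vanish along all loops of length at most $2I$ based at $N$.
If the claim fails, there are $h=\lfloor2L\rfloor+1$ such loops, representing elements $w_1,\ldots,w_h\in N$, whose sums $\theta_1,\ldots,\theta_h$ are linearly independent
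functionals on $\Omega$. Note that $\theta_i(\omega_\chi)\equiv\arg\chi(w_i)\pmod{2\pi}$ and $|\theta_i(\omega_\chi)|\leq4I^{3/2}\eta$.
Since $D^{h/2}>|G|$, there is a relation $\sum a_iw_i=0$ in $N/F$ with $|a_i|\leq\sqrt D$, not all zero.
For every $\chi\in\mathcal X$, the number $\sum a_i\theta_i(\omega_\chi)$ lies in $2\pi\Z$ and has absolute value less than $1$, so it vanishes.
This contradicts independence.

Cover the ball of radius $\sqrt{8\lambda}$ in $\Omega$ by at most $13^{2L}$ sets of diameter at most $\sqrt\lambda$. Suppose that $\omega_\chi$ and $\omega_{\chi_0}$ lie in the same set,
and choose $\psi$ with $\|\omega_\chi-\omega_{\chi_0}+\nabla\psi\|^2\leq\lambda$. The function
$$
u=\exp(i\psi)\,\frac{f_\chi\overline{f_{\chi_0}}}{|f_\chi f_{\chi_0}|}\in\mathcal H_{\chi\overline{\chi_0}}
$$
has modulus one, and $\langle\Delta u,u\rangle=\frac12\E|u(xs)-u(x)|^2\leq\lambda/2$. So $\Delta$ has an eigenvalue below $\lambda_k$ on $\mathcal H_{\chi\overline{\chi_0}}$.
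For fixed $\chi_0$ these spaces are distinct, and there are at most $k-1$ eigenvalues below $\lambda_k$. Each set therefore accounts for at most $k-1$ characters.
\end{proof}

\subsection{A lower bound at small diameter}

As in \cite{dOrsi}, the multiplicity comes from a code with many words of minimum weight; ours is the rank-metric code of Delsarte and Gabidulin.
We add further generators which reduce the doubling constant but do not split the second eigenvalue.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For a large integer $i$, put $J=2^{2i+1}$, $n=2^{4J}$, $b=2^{2J+i}$ and $a=2b$, so that $ab=nJ$.
Let $U=\F_{2^a}^{\,b+1}$, with coordinates indexed by $0,\ldots,b$, and let $U_0$ be the last coordinate axis. The other coordinates form a copy of $\F_2^{nJ}$.
Split it into $J$ blocks of dimension $n$, and split the $j$th block, for $0\leq j<J$, into $2^j$ {\em cells} of dimension $n/2^j$. Define
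$$
S_1=\bigcup_{\textrm{cells }V}\big((V\setminus\{0\})+U_0\big),\qquad T=\big\{(yx,yx^2,yx^4,\ldots,yx^{2^b}):x,y\in\F_{2^a}\setminus\{0\}\big\}.
$$
Distinct pairs $(x,y)$ give distinct elements of $T$. With $H=\F_2^{3n}$, take
$$G=U\times H,\qquad S=(S_1\times\{0\})\cup\big(T\times(H\setminus\{0\})\big).$$

We first estimate $c$. For $j\leq J$, the first $j$ blocks contain fewer than $2^j$ cells, so $|B(2^j)|\geq2^{nj}$.
For an upper bound on $|B(R)|$, let $1\leq R\leq2^{J+1}$. There are at most $2^{2^J}\leq2^n$ choices for the set of cells used by a word.
Any $R$ cells span dimension at most $\sum_j\min(n,Rn/2^j)\leq n\log R+3n$. The generators from $T$ contribute a factor of at most $2^{2aR}\leq2^n$, and $|U_0||H|\leq2^{4n}$.
So $\log|B(R)|=n\log R+O(n)$ in this range. Also $|G|\leq2^{4n}|B(2^J)|$. It follows that $2^n\leq|S|\leq c\leq2^{O(n)}$.

The characters of $U$ are $u\mapsto(-1)^{\operatorname{Tr}\sum\phi_ju_j}$, indexed by the $\F_2$-linear polynomials $\phi(x)=\sum_{j\leq b}\phi_jx^{2^j}$.
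If $\phi\neq0$, its kernel has dimension $\kappa\leq b$, and the character sum over $T$ is
$$
\sum_{x,y\neq0}(-1)^{\operatorname{Tr}(y\phi(x))}=2^a(2^\kappa-2)+1.
$$
If $\kappa=b$, then $\phi_b\neq0$, so the sum over $S_1$ vanishes. All such $\phi$, paired with the trivial character of $H$, therefore give the same adjacency eigenvalue
$(|H|-1)(2^a(2^b-2)+1)$. Since $|S_1|,|T|\leq2^{2n}$, every other non-trivial character of $G$ gives a smaller one.

For each $b$-dimensional $\F_2$-subspace $V\subseteq\F_{2^a}$, the polynomial $\prod_{v\in V}(x-v)$ is linear and has $\kappa=b$.
There are at least $2^{b^2}$ such subspaces. Hence $m_2\geq2^{b^2}=2^{(n\log n)/8}=c^{\Omega(\log\log c)}$.
\end{proof}

\end{document}
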